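\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\pt}{\partial_\tau}
\newcommand{\pz}{\partial_z}
\newcommand{\kk}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\mfE}{\mathfrak{E}}

\title{On Oppenheimer--Snyder Collapse with Pressure for the Einstein--Euler Equations with a Physical Vacuum Boundary}
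\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Einstein--Euler equations for a ball of gas with a physical vacuum boundary. The equation of state is causal and barotropic, behaves like $p\sim\rho^{1+1/\alpha}$ with $\alpha\in\mathbb N$ at low density, and has a limiting squared sound speed in $(\frac19,1)$. The polytrope with exponent $\frac43$ is an example. We construct an open class of smooth, spherically symmetric, asymptotically flat data without trapped spheres, and we determine their entire future development. No shock forms, a black hole appears, and every fluid particle reaches a curvature singularity in finite proper time. The singularity is spacelike everywhere, including at the center. The sound speed becomes relativistic along the way, so the solutions do not remain close to dust.
\end{abstract}

\tableofcontents

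\section{Introduction}
In this article, we study an isolated ball of gas moving under its own gravity. The unknowns are a Lorentzian metric $g$, the particle density $n\ge0$, and a future-directed unit timelike vector field $u$. They satisfy the Einstein--Euler equations
\begin{equation}\label{EE}
G_{\mu\nu}=8\pi T_{\mu\nu},\qquad T_{\mu\nu}=(\rho+p)u_\mu u_\nu+pg_{\mu\nu}.
\end{equation}
The gas is barotropic, so $\rho=\rho(n)$ and $p=n\rho'(n)-\rho$. We write $c_s^2=dp/d\rho$ and $h=\log\rho'(n)$, so that $dh=c_s^2\,dn/n=dp/(\rho+p)$. The equation $\nabla^\mu T_{\mu\nu}=0$ then says that $nu$ is divergence-free and that the acceleration is minus the gradient of $h$ orthogonal to $u$. The gas is surrounded by vacuum, and its surface is a \emph{physical vacuum boundary}: $c_s^2$ vanishes there like the distance to the surface.

Fix an integer $\alpha\ge1$, set $\kk=1/\alpha$ and $y=n^\kk$, and write
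\[
\rho=n\,\calR(y),\qquad p=w(y)\rho,\qquad \calR(0)=1.
\]
Thus $\kk y\calR'=w\calR$. We make three assumptions on the equation of state.
\begin{itemize}
\item[(A1)] $w\in C^\infty([0,\infty))$ and $w(0)=0<w'(0)$.
\item[(A2)] $0<c_s^2\le1$ for $y>0$.
\item[(A3)] There are $k\in(\frac19,1)$ and $\sigma>0$ such that $|\p_y^j(w-k)|\le C_j(1+y)^{-\sigma-j}$ for all $j\ge0$.
\end{itemize}
These imply $\sup w<1$, and that $c_s^2(1+y)/y$ is smooth and positive on $[0,\infty)$ with limit $k$. The relativistic polytropes
\[
p=Kn^\gamma,\qquad \rho=n+\frac{p}{\gamma-1},\qquad \gamma=1+\frac1\alpha,\quad 2\le\alpha\le8,
\]
satisfy (A1)--(A3). The value $\gamma=\frac43$ describes massive particles coupled to radiation. Another example is $p=\rho^{1+\kk}$ up to any density at which $c_s<1$, continued suitably beyond that density.

\subsection{History and Background}
On a Minkowski background, local well-posedness with a physical vacuum boundary is due to Disconzi--Ifrim--Tataru \cite{DIT}. Disconzi--Hu--Luo \cite{DHL} then found an open class of spherically symmetric solutions that expand forever, in analogy with the Newtonian theory of Sideris \cite{Sideris} and Had\v zi\'c--Jang \cite{HJ}. They point to the long-time behavior of stars, with black holes among the possible end states, as the wider problem behind their work. For static relativistic stars, the linearized dynamics are analyzed in \cite{HLR,HL} for a gas and in \cite{HX} for a liquid. Makino \cite{Makino} constructed solutions near such stars on finite time intervals.

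The standard picture of a star collapsing to a black hole goes back to Oppenheimer--Snyder \cite{OS}. They treated a homogeneous ball of \emph{pressureless} dust, for which \eqref{EE} reduces to ordinary differential equations. The ball falls through its Schwarzschild radius and ends on a spacelike singularity. Within the dust model this picture is fragile. A density that is peaked at the center typically produces a central singularity that emits light rays, as shown by Eardley--Smarr \cite{ES}, Christodoulou \cite{C84} and Newman \cite{Newman}. It is therefore natural to ask whether the Oppenheimer--Snyder picture holds for a gas with pressure, and whether it is then stable.

The equations with pressure were formulated by Misner--Sharp \cite{MS} and solved numerically by May--White \cite{MW}. Formal expansions near the singularity appear in Lifshitz--Khalatnikov \cite{LK}. On the rigorous side, Smoller--Temple \cite{ST} matched a homogeneous fluid to a static one across a shock, and Christodoulou \cite{C95} studied a two-phase model. Burtscher--LeFloch \cite{BL} proved the formation of trapped surfaces for weak solutions with a linear equation of state. Self-similar naked singularities were found numerically by Ori--Piran \cite{OP} and constructed by Guo--Had\v zi\'c--Jang \cite{GHJ2}; see \cite{LLZ} for their instability. Among other matter models, Andr\'easson--Rein \cite{AR} followed a collisionless gas near the Oppenheimer--Snyder solution until trapped surfaces form, and Christodoulou \cite{C91} described singularity formation for a scalar field. The closest analogue of our result is Newtonian. For $1<\gamma<\frac43$, Guo--Had\v zi\'c--Jang \cite{GHJ1} constructed a family of Euler--Poisson stars that collapse completely and are approximated by dust.

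To our knowledge, no solution of \eqref{EE} describing a ball of gas with a physical vacuum boundary has previously been followed from untrapped data to the end of its collapse. We do this for an open set of data.

\begin{thm}[Main Theorem: a Rough Version]
Assume (A1)--(A3). There is a non-empty open set of smooth, spherically symmetric, asymptotically flat data for \eqref{EE} with the following properties. Each member is a ball of gas with a physical vacuum boundary and without trapped spheres, and the ratio $2M/R$ of its Schwarzschild radius to its radius can be arbitrarily small. The future development has the Penrose diagram of the Oppenheimer--Snyder solution:
\begin{itemize}
\item the gas stays smooth, and its surface stays a physical vacuum boundary;
\item future null infinity is complete, and the whole gas falls into a black hole;
\item the spacetime ends on a spacelike boundary on which the curvature blows up.
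\end{itemize}
\end{thm}

The precise statement, with the blow-up rates, is Theorem \ref{thm:main}.

\begin{rmk}
\begin{enumerate}
\item Our density profiles have a non-degenerate maximum at the center. For dust, such profiles lead to a locally naked singularity \cite{C84,Newman}. Here the pressure is tiny at the initial time, and yet no part of the singularity is visible, even from inside the black hole.
\item Openness is meant within spherical symmetry and in a $C^N$ topology. The data describe a very massive body in nearly free fall, whose density is nearly flat at the center.
\item Integrality of $\alpha$ makes $\rho$ smooth up to the surface. The bound $k>\frac19$ enters only in Lemma \ref{lem:small}. We make no claim when either condition fails.
\end{enumerate}
\end{rmk}

\subsection{Main Difficulties and Methodology}
There are four main difficulties.
\begin{enumerate}
\item \textbf{The pressure does not stay small.} In the expanding regime of \cite{DHL} the sound speed decays. In a collapse, $c_s^2$ tends to $k$ along every interior world line, and the pressure changes the leading order dynamics.
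\item \textbf{The singular time is unknown.} It varies from one fluid shell to the next and depends on the perturbation.
\item \textbf{The center is delicate.} The collapse is isotropic at the center and strongly anisotropic elsewhere. The transition takes place in a region that shrinks to a point. The sign of the shear, which vanishes to second order at the center, must be preserved there.
\item \textbf{Degeneracy at both ends.} The equations degenerate at the center and at the surface. A second shrinking layer develops at the surface, across which $c_s^2$ rises from $0$ to nearly $k$.
\end{enumerate}

\subsubsection{Methodology}
We label each shell by its initial area radius $a$ and use $\tau=\log(a/r)$ as time. Every shell then becomes singular at $\tau=\infty$, which removes the second difficulty. Dropping the spatial curvature and the pressure gradient, but keeping the pressure itself, leaves an ODE on each shell. Its solution is our background. This is the velocity-dominated approximation of \cite{LK,ELS}.

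The background defines a length scale $L$ that resolves both shrinking layers. The key estimate, Lemma \ref{lem:small}, says that sound travels only a small fraction of $L$ per unit time, and that this fraction decays exponentially. In this sense we keep the mechanism of \cite{DHL,HJ}, although the sound speed is no longer small. As in \cite{GHJ1}, flatness of the initial density at the center is essential.

After one differentiation, the perturbation equations become a regular symmetric hyperbolic system on a sphere of dimension $2\alpha+10$. This handles both degeneracies at once and gives local existence. Viewing a vacuum boundary as the origin of a higher-dimensional space is an idea we take from Makino \cite{Makino}. Finally, we combine a sharp pointwise estimate with a crude top order estimate, in the spirit of the work on Big Bang formation by Rodnianski--Speck \cite{RS} and Fournodavlos--Rodnianski--Speck \cite{FRS}. We measure the top order norm on shrinking balls, which produces damping proportional to the number of derivatives.

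\subsection{Organization of the Paper}
\begin{itemize}
\item Section \ref{sec:setup} contains the reduced equations, the data and the background.
\item Section \ref{sec:functional} introduces the weights and norms.
\item Section \ref{sec:blocks} estimates the propagation speed and normalizes the equations.
\item Section \ref{sec:lwp} derives the symmetric hyperbolic system and proves local existence.
\item Sections \ref{sec:low} and \ref{sec:high} contain the pointwise and the top order estimates.
\item Section \ref{sec:main} states and proves the main theorem.
\end{itemize}

\subsection{List of Notations}
\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. Constants may depend on the equation of state, on the numbers $\mu_*,A_*$ of Definition \ref{def:data}, and on the number of derivatives involved. They are independent of $\delta$ and $\tau$.
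\item $C_0$ denotes a constant that is also independent of the regularity index $N$.
\item We write $z=a^2$ and $q=z(1-z)$. The parameter $\delta>0$ is always assumed small.
\end{itemize}

\section{A Lagrangian Formulation of the Einstein--Euler Equations in Spherical Symmetry}\label{sec:setup}

\subsection{The Reduced Equations}
We take the initial radius $R$ of the gas as the unit of length, so that $a,z\in[0,1]$, and we put $r=ae^{-\tau}$. The unknowns are three functions $b>0$, $\Gamma$, $\sm>0$ of $(\tau,z)$, with $b=\Gamma=1$ at $z=0$. Set
\[
m=\tfrac12a^3\sm,\qquad U=-\sqrt{\Gamma^2-1+ze^\tau\sm},\qquad H=-U/r,\qquad \Upsilon=\Gamma-b^{-1}.
\]
We only consider solutions with $U^2/z>0$. The metric and the velocity are
\begin{equation}\label{metric}
g=-(\theta^0)^2+(\theta^1)^2+r^2g_{S^2},\qquad \theta^0=\frac1H\Big(d\tau+b\Upsilon\frac{da}a\Big),\qquad \theta^1=e^{-\tau}b\,da,\qquad u=H\pt .
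\end{equation}
The dual frame is
\[
e_0=u,\qquad e_1=r^{-1}\calD,\qquad \calD:=2zb^{-1}\pz-\Upsilon\pt .
\]
We have $e_0r=U$, $e_1r=\Gamma$ and $\Gamma^2-U^2=1-2m/r$, so $m$ is the Misner--Sharp mass. Smooth functions $b,\Gamma,\sm$ of $(\tau,z)$ give a metric that is smooth in Cartesian coordinates on the closed unit ball.

Conservation of particles is built in through a constant $\mu>0$ and a profile $\phi(z)$:
\begin{equation}\label{density}
8\pi n=\frac{3\mu\phi^\alpha e^{3\tau}}{b},\qquad y=\delta\phi\Big(\frac{e^{3\tau}}b\Big)^\kk,\qquad \delta:=\Big(\frac{3\mu}{8\pi R^2}\Big)^\kk .
\end{equation}
Here $n,\rho,p$ are expressed in the new unit of length, while $y$ keeps its original value. Thus small $\delta$ means large $R$. The ratio of the density to the mean enclosed density is
\begin{equation}\label{Omega}
\Omega:=\frac{4\pi r^3\rho}{3m}=\frac{\mu\phi^\alpha\calR(y)}{\sm b}.
\end{equation}
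Writing $f:=\pt\log b$, our main system is
\begin{subequations}\label{main}
\begin{align}
\pt\Gamma&=\calD h=c_s^2\big[2zb^{-1}\pz\log(\phi^\alpha/b)-\Upsilon(3-f)\big],\label{mainG}\\
U^2f&=\tfrac32ze^\tau\sm\,(1-\Omega)+\Gamma^2-1-\calD\Gamma,\label{mainb}\\
\pt\log\sm&=3w\Omega.\label{mainm}
\end{align}
\end{subequations}
It comes with the constraint
\begin{equation}\label{constraint}
\sm+\tfrac23z\pz\sm=\mu\phi^\alpha\calR(y)\,(\Gamma+w\Upsilon).
\end{equation}

\begin{lem}\label{lem:EE}
A smooth solution of \eqref{main} that satisfies \eqref{constraint} at $\tau=0$ defines a solution of \eqref{EE}.
\end{lem}
\begin{proof}
We work in $0<a<1$ and conclude by continuity. Let $\calK=e_0\log(e^{-\tau}b)=H(f-1)$ and $\nabla_uu=Ae_1$. Then $[e_0,e_1]=Ae_0-\calK e_1$. Equations \eqref{main} and \eqref{density} read
\begin{equation}\label{frame}
\begin{gathered}
e_0\Gamma=-Ue_1h,\qquad U\calK=e_1\Gamma+4\pi r\rho-m/r^2,\qquad e_0m=-4\pi r^2pU,\\
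e_0\rho=-(\rho+p)(\calK+2U/r).
\end{gathered}
\end{equation}
Given \eqref{mainm}, the constraint is equivalent to the vanishing of $\calC:=e_1m-4\pi r^2\rho\Gamma$.

Applying $e_1$ to $U^2=\Gamma^2-1+2m/r$ gives $e_1U=\Gamma\calK+\calC/(rU)$. Applying the commutator to $r$ then gives $A+e_1h=-\calC/(rU^2)$. Applying the commutator to $m$, and using \eqref{frame} and $e_1p=(\rho+p)e_1h$, we find
\[
e_0\calC+\calK\calC=-4\pi r^2p\,\big[U(A+e_1h)+e_1U-\Gamma\calK\big]=0 .
\]
Hence $\calC=0$ and $A=-e_1h$, so $\nabla^\mu T_{\mu\nu}=0$. Applying $e_0$ to the formula for $U^2$ gives $e_0U=A\Gamma-m/r^2-4\pi rp$.

Every spherically symmetric metric satisfies, on the two-dimensional quotient,
\[
\nabla_i\nabla_jr=\frac m{r^2}g_{ij}-\frac r2\big(G_{ij}-g_{ij}g^{kl}G_{kl}\big).
\]
The $00$, $01$ and $11$ components of the left side are $e_0U-A\Gamma$, $e_0\Gamma-AU$ and $e_1\Gamma-\calK U$. Therefore $G_{11}=8\pi p$, $G_{01}=0$ and $G_{00}=8\pi\rho$. The angular components of \eqref{EE} follow from the Bianchi identity, because $dr\ne0$.
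\end{proof}

\subsection{Admissible Data}
\begin{defn}\label{def:data}
Fix $\mu_*\in(0,\frac14)$, $A_*>1$ and an integer $N_*$. Given $R$ and $\mu$, define $\delta$ by \eqref{density} and put $z_*=\delta^{1/4}$. The data $(R,\mu,\phi,\mathring b,\mathring\Gamma)$, with $\phi,\mathring b,\mathring\Gamma\in C^\infty([0,1])$, are \emph{admissible} if $\mu_*<\mu<2\mu_*$ and the following hold.
\begin{enumerate}
\item (Density profile) $\phi(0)=1$, $\phi(1)=0$, and
\[
-\phi'>A_*^{-1}(z+z_*)^\alpha,\qquad |\phi^{(j+1)}|<A_*(z+z_*)^{\alpha-j}\quad(0\le j\le N_*).
\]
\item (Nearly free fall) $\mathring b(0)=\mathring\Gamma(0)=1$, and $\|\mathring b-1\|_{C^{N_*}}+\|\mathring\Gamma-1\|_{C^{N_*}}<\delta^{\alpha+1}$.
\end{enumerate}
We prescribe $(b,\Gamma)=(\mathring b,\mathring\Gamma)$ at $\tau=0$, and take for $\sm$ the unique bounded solution of \eqref{constraint}.
\end{defn}

Note that $\phi\approx1-z$. For $A_*$ large depending on $\alpha$, and for every $N_*$, an example is $\mathring b=\mathring\Gamma=1$ with
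\[
\phi(z)=\frac{(1+z_*)^{\alpha+1}-(z+z_*)^{\alpha+1}}{(1+z_*)^{\alpha+1}-z_*^{\alpha+1}} .
\]

\begin{rmk}
Apart from normalizations, the conditions are strict inequalities. Moreover, any spherically symmetric data set near an admissible one has the above form. One takes $a=r$ on the initial slice and reads off $\mathring b$ from $\theta^1$, $\mathring\Gamma$ from $e_1r$, and $\mu,\phi$ from $n$. Since $U\neq0$, the radial component of the second fundamental form is determined by the constraints. So the admissible data form an open set of spherically symmetric data on the ball.
\end{rmk}

\subsection{The Collapsing Background}
Let $\sm_0$ be the bounded solution of \eqref{constraint} at $\tau=0$ with $b=\Gamma=1$:
\begin{equation}\label{m0}
\sm_0(z)=\tfrac32\int_0^1s^{1/2}\varrho(sz)\,ds,\qquad \varrho=\mu\phi^\alpha\calR(\delta\phi).
\end{equation}
The background $(\bar b,\bar\sm)$ solves \eqref{mainb} and \eqref{mainm} with $\Gamma$ replaced by $1$:
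\begin{equation}\label{background}
\pt\log\bar b=\tfrac32\Lambda,\qquad \pt\log\bar\sm=3\bar w(1-\Lambda),\qquad (\bar b,\bar\sm)|_{\tau=0}=(1,\sm_0).
\end{equation}
Here a bar denotes evaluation on the background, and $\Lambda:=1-\bar\Omega$.

Differentiating \eqref{Omega} and using \eqref{mainm} gives, for the solution and the background alike,
\begin{equation}\label{dOmega}
\pt\log\Omega=3w(1-\Omega)-(1+w)f .
\end{equation}
In particular,
\begin{equation}\label{logistic}
\pt\Lambda=\tfrac32(1-\bar w)\Lambda(1-\Lambda),\qquad \Lambda|_{\tau=0}=\Lambda_0=z\lambda_0,\qquad \lambda_0:=-\tfrac23\pz\log\sm_0 .
\end{equation}
We have $-\varrho'=\alpha\mu\phi^{\alpha-1}(1+w)\calR\cdot(-\phi')$ and $s(z+z_*)\le sz+z_*\le z+z_*$. So \eqref{m0} gives
\begin{equation}\label{lambda0}
\sm_0\approx1,\qquad \lambda_0\approx(z+z_*)^\alpha,\qquad |\pz^j\lambda_0|\lesssim\lambda_0\,(z+z_*)^{-j}.
\end{equation}
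For the lower bound, restrict the integral to $\frac14\le s\le\frac12$. Since $0\le\Lambda_0\le1$, the background exists for all $\tau\ge0$, and $\Lambda\in[0,1]$ is nondecreasing in $\tau$.

We define
\begin{equation}\label{weights}
\begin{gathered}
\lambda=\frac\Lambda z,\qquad y_*=\delta\Big(\frac{e^{3\tau}}{\bar b}\Big)^\kk,\qquad c^2=\frac{y_*}{1+\bar y},\qquad V^2=e^\tau\bar\sm,\\
L^{-2}=\frac1{z+z_*}+\lambda+c^2,\qquad W=\Lambda cVL .
\end{gathered}
\end{equation}
Note that $\bar y=\phi y_*$ and $\pt\log y_*=3\kk(1-\frac12\Lambda)\ge\frac32\kk$. Thus $\lambda$ and $c$ are nondecreasing in $\tau$, and $L$ is nonincreasing. It follows that $\lambda c^2L^2$ is nondecreasing, since its reciprocal is a sum of nonincreasing terms. As $W^2=z\Lambda V^2\cdot\lambda c^2L^2$, we obtain
\begin{equation}\label{Wgrows}
\pt\log W\ge\pt\log V\ge\tfrac12 .
\end{equation}
For $z\le\frac12$ we have $c\lesssim1$, and for $z\ge\frac12$ we have $\lambda\le2$. Together with $(1-z)c^2\lesssim1$, this gives
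\begin{equation}\label{Lbasic}
q\lesssim L^2\lesssim1,\qquad \varkappa:=\lambda c^2L^2\lesssim1 .
\end{equation}

\subsection{Perturbation Variables}
We define $Z=(Z_1,Z_2,Z_3)$ by
\begin{equation}\label{Z}
b=\bar b\,e^{\Lambda Z_1},\qquad \Gamma=1+WZ_2,\qquad \sm=\bar\sm\,e^{\Lambda Z_3}.
\end{equation}
Both $\Lambda$ and $W$ vanish simply at $z=0$. So the conditions at the center are built in, and perturbations are measured relative to the background shear.

\section{Functional Setup}\label{sec:functional}

\subsection{Weights and Symbols}
Let $\eta_0>0$ be a small constant, fixed in Proposition \ref{prop:normal}. For a positive function $\omega(\tau,z)$, let $\calO(\omega)$ denote the class of smooth functions $F(\tau,z,Z)$, defined for $\tau\ge0$, $z\in[0,1]$ and $|Z|\le\eta_0$, such that
\[
|\pt^i\pz^j\p_Z^lF|\lesssim\omega L^{-2j}.
\]
We use such bounds only up to order $N+2$, where $N$ is chosen in Section \ref{sec:high}, and we take $N_*=N+10$. Bounds of a given order have constants independent of $N$. We call $\omega$ a \emph{weight} if $\omega\in\calO(\omega)$. Products, real powers and sums of weights are weights. A function in $\calO(1)$ is \emph{elliptic} if it is bounded below by a positive constant.

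\begin{lem}\label{lem:background}
The functions $\bar b,\bar\sm,\lambda,y_*,1+\bar y,c,V,L$ are weights. Moreover
\[
(1-z)\pz\log\bar b\in\calO(\lambda),\qquad 1-\bar b^{-1}\in\Lambda\,\calO(1).
\]
\end{lem}
\begin{proof}
Let $B=\log\bar b$ and $J=\frac32\int_0^\tau(1-\bar w)$, so that $\pt J\approx1$. By \eqref{logistic}, $\Lambda=\Lambda_0e^J/D$ with $D=1+\Lambda_0(e^J-1)$. Hence
\begin{equation}\label{BJ}
\pt B=\tfrac32\Lambda_0e^J/D,\qquad \pt J=\tfrac32\big(1-w(\delta\phi e^{\kk(3\tau-B)})\big),\qquad B=J=0\ \text{ at }\tau=0 .
\end{equation}
Fix $(\tau_1,z_1)$ and put $L_1=L(\tau_1,z_1)$. We view \eqref{BJ} as an ODE for $(B,J)$ with the parameter $\zeta=(z-z_1)/L_1^2$, and evaluate everything at $\zeta=0$ and $\tau\le\tau_1$. There $L_1^2\lambda\le1$ and $L_1^2c^2\le1$. By \eqref{lambda0} and Definition \ref{def:data}, for $i\ge1$,
\[
|\p_\zeta^i\Lambda_0|\lesssim L_1^2\lambda_0,\qquad |\p_\zeta^i\phi|\lesssim L_1^2 .
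\]
We also have $e^J/D=\lambda/\lambda_0$, and for $i\ge1$ and $l\ge0$,
\[
|\p_J^i\Lambda|\lesssim\Lambda/D,\qquad |\p_{\Lambda_0}^i\p_J^l\Lambda|\lesssim(e^J/D)^i/D .
\]
Together with (A3), this shows that all derivatives of positive order in $(\zeta,B,J)$ of the two right sides of \eqref{BJ} are bounded, respectively, by constant multiples of
\[
\omega_1=(z_1+L_1^2)\frac\lambda D,\qquad \omega_2=\frac{(\phi+L_1^2)\,y_*}{(1+\phi y_*)^{1+\sigma}} .
\]
Changing variables to $J$ in the first case and to $y_*$ in the second, we find
\begin{equation}\label{integrable}
\int_0^{\tau_1}\omega_1\,d\tau\lesssim(z_1+L_1^2)\lambda(\tau_1)\le2,\qquad \int_0^{\tau_1}\omega_2\,d\tau\lesssim(\phi+L_1^2)c^2(\tau_1)\le2 .
\end{equation}
The pair $\p_\zeta^j(B,J)$ solves a linear system with coefficients $O(\omega_1+\omega_2)$. Its source is a polynomial in lower derivatives, with coefficients of the same size. Induction and Gr\"onwall's inequality give $|\p_\zeta^j(B,J)|\lesssim1$ for $j\ge1$. The first equation then gives
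\begin{equation}\label{dB}
|\p_\zeta^jB(\tau_1)|\lesssim(z_1+L_1^2)\lambda(\tau_1).
\end{equation}

Consequently the logarithms of $\bar b$, $D$, $\lambda=\lambda_0e^J/D$, $y_*$, $1+\bar y$ and $\calR(\bar y)$ have bounded $\zeta$-derivatives. By \eqref{Omega}, so does the logarithm of
\[
\bar\sm=\frac{\sm_0D\,\calR(\bar y)}{\bar b\,\calR(\delta\phi)} .
\]
Time derivatives are expressed through the same quantities by the ODEs. This proves the claims about weights.

The bound for $(1-z)\pz B$ follows from \eqref{dB}, since $(1-z+L^2)(z+L^2)\lesssim L^2$. Finally,
\[
\frac{1-\bar b^{-1}}z=\frac32\int_0^\tau\lambda(\tau')\frac{\bar b(\tau')}{\bar b(\tau)}\,d\tau' .
\]
The integrand is a product of weights and $L$ is nonincreasing, so the left side bounds its own $L^2\pz$-derivatives. It is at most $1/z$, which is $\lesssim\lambda$ if $\Lambda\ge\frac12$. If $\Lambda\le\frac12$, then $\pt\lambda\gtrsim\lambda$ on $[0,\tau]$, and it is again $\lesssim\lambda$. Time derivatives are handled by $\pt(1-\bar b^{-1})=\frac32\Lambda/\bar b$.
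\end{proof}

In particular $|\pz L^2|\lesssim1$. We deduce a division property:
\begin{equation}\label{division}
F\in\calO(1),\quad F|_{z=0}=F|_{z=1}=0\quad\Longrightarrow\quad F\in qL^{-2}\,\calO(1).
\end{equation}
Indeed, this is clear where $q\gtrsim L^2$. Where $q\ll L^2$, the function $L$ is comparable to its value at the nearest endpoint, and Taylor's formula applies.

\subsection{Norms on a Sphere}
Let $S$ be the unit sphere in $\R^7\times\R^{2\alpha+4}$, of dimension $d=2\alpha+10$. For $x=(x',x'')\in S$ put $z=|x'|^2$. By Whitney's theorem on even functions, the smooth functions on $S$ invariant under $O(7)\times O(2\alpha+4)$ are the smooth functions of $z\in[0,1]$. Likewise, the smooth invariant vector fields have the form $\xi(z)\nabla z$ with $\xi$ smooth. We have $|\nabla z|^2=4q$ and
\begin{equation}\label{div}
\tfrac14\operatorname{div}(\xi\nabla z)=\pz(q\xi)+\Big(\tfrac52(1-z)-(\alpha+1)z\Big)\xi .
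\end{equation}
By \eqref{Lbasic}, every $F\in\calO(\omega)$ satisfies $|\nabla^jF|\lesssim\omega L^{-j}$ on $S$. The vector field $\mathsf n:=\nabla z/L$ satisfies $|\nabla^j\mathsf n|\lesssim L^{-j}$.

Let $\beta>0$ be the constant of Lemma \ref{lem:small} below, and set
\[
\ell(\tau,x)=\ell_0e^{-\beta\tau}L .
\]
Since $|\nabla L|\lesssim1$, we can fix $\ell_0$ so small that $\ell$ varies by at most a factor of $2$ on each ball $B(x,4\ell(\tau,x))$. For a tensor field $\calZ$ at time $\tau$, define
\[
\|\calZ\|_j^2=\sum_{i\le j}\ \sup_{x\in S}\ \ell(\tau,x)^{2i-d}\int_{B(x,\ell(\tau,x))}|\nabla^i\calZ|^2 .
\]
After rescaling each ball to unit size, these are ordinary Sobolev norms. So for $N>\frac d2+3$ the norm $\|\cdot\|_N$ is an algebra norm, and for every $\eta>0$,
\begin{equation}\label{interp}
\sum_{i\le2}\sup_S\ell^i|\nabla^i\calZ|\lesssim\|\calZ\|_{N-1}\le\eta\|\calZ\|_N+C_\eta\sup_S|\calZ| .
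\end{equation}

\section{Building Block Expressions}\label{sec:blocks}

\subsection{Smallness of the Propagation Speed}
Three weights govern the terms that were dropped in \eqref{background}:
\[
\eps_1=\frac c{\bar bVL},\qquad \eps_2=\frac{\lambda cL}V,\qquad \eps_3=\frac{(1-z+L^2)c}{VL}.
\]
The first is the speed of sound on $S$, measured in units of $L$.

\begin{lem}\label{lem:small}
There is $\beta\in(0,\frac1{100})$, depending only on the equation of state, such that
\[
\eps_1+\eps_2+\eps_3\lesssim\eps:=(\delta e^{-\tau})^{8\beta}.
\]
Moreover $\lambda/V^2\to0$ uniformly in $z$ as $\tau\to\infty$.
\end{lem}
\begin{proof}
Since $y_*\le\delta e^{3\tau}$ and $V^2\gtrsim e^\tau$, we have
\begin{equation}\label{s1}
\frac{\min(1,y_*)}{z_*V^2}\lesssim\delta^{-1/4}(\delta e^{3\tau})^{3/10}e^{-\tau}=\delta^{1/20}e^{-\tau/10}.
\end{equation}

\emph{The region $z\le z_*$.} By \eqref{background} and \eqref{logistic},
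\[
\pt\log(\lambda/\bar\sm)=\tfrac32(1-\Lambda)(1-3\bar w).
\]
Choose $k'$ with $\frac19<k'<\min(k,\frac13)$, and choose $y_1\ge1$ such that $w\ge k'$ on $[y_1,\infty)$. Then $1-3\bar w\le1-3k'+3k'\mathbf 1_{\{\bar y<y_1\}}$. Put $T=\frac\alpha3\log\frac1\delta$. Since $3\kk(1-\Lambda)\le\pt\log\bar y$ and $\bar y|_{\tau=0}\approx\delta$,
\[
\int_0^\tau(1-\Lambda)\mathbf 1_{\{\bar y<y_1\}}\,d\tau'\le\min(\tau,T)+C .
\]
Also $\lambda_0\approx z_*^\alpha=e^{-3T/4}$. Therefore
\begin{equation}\label{s2}
\frac\lambda{V^2}\lesssim\exp\Big(-\frac{3T}4-\frac{9k'-1}2\,\tau+\frac{9k'}2\min(\tau,T)\Big)\le\exp\Big(-\frac T4-\frac{9k'-1}2(\tau-T)_+\Big).
\end{equation}
The right side is bounded by a positive power of $\delta e^{-\tau}$. For $z\ge z_*$ we simply use $\lambda\le1/z_*$. This already shows that $\lambda/V^2\to0$.

\emph{The region $z\le\frac12$.} Here $c^2\lesssim\min(1,y_*)$, and
\[
\eps_1^2+\eps_2^2+\eps_3^2\lesssim\frac{c^2}{V^2L^2}\lesssim\frac{\min(1,y_*)}{V^2}\Big(\frac1{z_*}+\lambda\Big).
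\]
We conclude by \eqref{s1} and \eqref{s2}.

\emph{The region $z\ge\frac12$.} Here $\lambda\le2$ and $1-z\lesssim L^2$. So $\eps_2^2+\eps_3^2\lesssim c^2L^2/V^2\lesssim\min(1,y_*)/V^2$, and \eqref{s1} applies. Since $\Lambda_0\gtrsim1$, the quantity $1-\Lambda\le1/D$ decays exponentially. Hence $\bar b\approx e^{3\tau/2}$ and $y_*\lesssim\delta e^{3\tau/2}$, which gives
\[
\eps_1^2\lesssim y_*(1+y_*)\,\bar b^{-2}e^{-\tau}\lesssim\delta e^{-\tau}.\qedhere
\]
\end{proof}

\subsection{The Normalized Equations}
\begin{prop}\label{prop:normal}
If $\eta_0$ is small, then for $|Z|\le\eta_0$ we have $U^2\approx zV^2$ and $1-\Omega\approx\Lambda$, and \eqref{main} is equivalent to
\begin{equation}\label{normal}
\begin{aligned}
\pt Z_1&=F_1-P_1L^2\pz Z_2+R_1\,q\pz Z_1,\\
\pt Z_2&=F_2-P_2\,q\pz Z_1+R_2\,q\pz Z_2,\\
\pt Z_3&=F_3 .
\end{aligned}
\end{equation}
The following statements hold.
\begin{enumerate}
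\item (Size) $F_i\in\calO(1)$, $F_i|_{Z=0}\in\calO(\eps)$ and $R_i\in\calO(\eps)$. The functions $P_1/\eps_1$ and $P_2/\eps_1$ are elliptic.
\item (Endpoints) Both $\p_{Z_3}F_2$ and $\p_{Z_1}F_2+P_2\big(\frac52(1-z)-(\alpha+1)z\big)$ belong to $qL^{-2}\calO(1)$.
\item (Leading terms) We have $f=\frac32(1-\Omega)+\Lambda\mfE$, where
\[
|\mfE|\lesssim|Z_2|+\eps\big(1+q|\pz Z_1|+L^2|\pz Z_2|\big).
\]
Moreover
\[
\big|\pt Z_2+\big(\pt\log W+c_s^2(3-f)\big)Z_2\big|\lesssim\eps\big(1+|f|+q|\pz Z_1|\big).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\calO_*$ denote any term of the form $\calO(\eps)+\calO(1)Z_2$. Let $\calO(1)Z$ denote a linear combination of the $Z_i$ with coefficients in $\calO(1)$.

\medskip\noindent\textbf{Step 1} (Algebraic quantities). We have $y=\bar ye^{-\kk\Lambda Z_1}$. By (A1)--(A3), \eqref{Omega} and Lemma \ref{lem:background}, the function $c_s^2/((1-z)c^2)$ is elliptic, and
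\[
1-\Omega=\Lambda\big(1+\calO(1)Z\big),\qquad w-\bar w=\Lambda\,\calO(1)Z,\qquad 1-b^{-1}=\Lambda\,\calO(1).
\]
In particular $\Upsilon=WZ_2+\Lambda\,\calO(1)$. Subtracting \eqref{background} from \eqref{mainm} gives $\pt Z_3=\calO(1)Z$.

The definitions \eqref{weights} give
\[
\frac W{zV^2}=\frac{\varkappa\Lambda}W=\eps_2,\qquad \frac{W^2}{zV^2}=\Lambda\varkappa,\qquad \frac{c_s^2\Lambda}W\in\calO(\eps_3),\qquad c_s^2\Lambda\in\frac q{L^2}\,\varkappa\,\calO(1).
\]
Therefore
\begin{equation}\label{mixed}
\frac{\Upsilon W}{zV^2\Lambda}=\calO_*,\qquad \frac{c_s^2\Upsilon\Lambda}W=\frac q{L^2}\calO_* .
\end{equation}
The product of these two quantities is $c_s^2\Upsilon^2/(zV^2)$. Hence both $U^2$ and $U^2-c_s^2\Upsilon^2$ have the form $zV^2(e^{\Lambda Z_3}+\calO_*)$. They are comparable to $zV^2$ when $\eta_0$ and $\delta$ are small.

\medskip\noindent\textbf{Step 2} (Solving for the time derivatives). Define
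\begin{align*}
Q_\flat&=c_s^2\big[2zb^{-1}\pz\log(\phi^\alpha/b)-3\Upsilon\big],\\
F_\flat&=\tfrac32ze^\tau\sm(1-\Omega)+\Gamma^2-1-2zb^{-1}\pz\Gamma .
\end{align*}
Then \eqref{mainG} and \eqref{mainb} are equivalent to
\begin{equation}\label{solved}
f=\frac{F_\flat+\Upsilon Q_\flat}{U^2-c_s^2\Upsilon^2},\qquad \pt\Gamma=Q_\flat+c_s^2\Upsilon f .
\end{equation}
Insert $\log b=\log\bar b+\Lambda Z_1$ into $Q_\flat$. The functions $\phi'$, $(1-z)\pz\log\bar b$ and $(1-z)\pz\Lambda$ all lie in $\calO(\lambda)$, and $z\lambda c^2/(\bar bW)=\eps_1$. Thus
\begin{equation}\label{Qflat}
\frac{Q_\flat}W=-P\,q\pz Z_1-3c_s^2Z_2+\calO(\eps),\qquad P:=\frac{2c_s^2\Lambda}{(1-z)bW},
\end{equation}
and $P/\eps_1$ is elliptic.

In $F_\flat$ there is a cancellation at the center:
\[
\Gamma^2-1-2zb^{-1}\pz\Gamma=2WZ_2(1-b^{-1})+W^2Z_2^2-2z^2b^{-1}\pz(WZ_2/z).
\]
Since $W/z=\lambda cVL$ is a weight, we obtain
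\begin{equation}\label{Fflat}
\frac{F_\flat}{zV^2\Lambda}=\frac32e^{\Lambda Z_3}\frac{1-\Omega}\Lambda-\frac{2\bar b}b\,\eps_1L^2\pz Z_2+\calO_* .
\end{equation}
Combining \eqref{mixed}--\eqref{Fflat} yields
\begin{equation}\label{fformula}
\frac f\Lambda=\frac32\,\frac{1-\Omega}\Lambda+\calO_*-P_1L^2\pz Z_2+R_1q\pz Z_1,
\end{equation}
with $P_1/\eps_1$ elliptic and $R_1=P\,\calO_*$.

By \eqref{Z} and \eqref{solved},
\[
\pt Z_1=\frac f\Lambda-\frac32-Z_1\pt\log\Lambda,\qquad \pt Z_2=\frac{Q_\flat}W+\frac{c_s^2\Upsilon\Lambda}W\,\frac f\Lambda-Z_2\,\pt\log W .
\]
This gives \eqref{normal} and statement 1, with $P_2=P(1+qL^{-2}\calO_*)$. Statement 3 follows from \eqref{fformula}, \eqref{Qflat} and $c_s^2\Upsilon/W=c_s^2Z_2+\calO(\eps)$.

\medskip\noindent\textbf{Step 3} (The endpoints). By \eqref{mixed}, at $z=0$ and $z=1$ we have $P_2=P$ and $F_2=Q_\flat/W-Z_2\pt\log W$. This is independent of $Z_3$.

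At $z=0$, the sound speed does not depend on $Z$. There $\pz b=\pz\bar b+\lambda Z_1$ and
\[
Q_\flat/z=c_s^2\big[2\alpha\phi'-5\pz b-3(W/z)Z_2\big].
\]
Hence $\p_{Z_1}F_2=-5c_s^2\lambda z/W=-\frac52P$.

At $z=1$, only the term containing $\phi'/\phi$ survives in $Q_\flat$, and $Q_\flat/W=-\alpha P/\Lambda$. There $P$ depends on $Z$ only through the factor $e^{-(1+\kk)\Lambda Z_1}$. Hence $\p_{Z_1}F_2=\alpha(1+\kk)P=(\alpha+1)P$.

Statement 2 now follows from \eqref{division}.
\end{proof}

\section{The Differentiated Equations and Local Existence}\label{sec:lwp}
Write \eqref{normal} as $\pt Z=\calG(\tau,z,Z,\pz Z)$. We treat $\xi=\pz Z$ as a new unknown and consider
\begin{equation}\label{extended}
\pt Z=\calG(\tau,z,Z,\xi),\qquad \pt\xi=\pz\calG+\p_Z\calG\,\xi+\p_\xi\calG\,\pz\xi .
\end{equation}
Any solution satisfies $\pt(\pz Z-\xi)=\p_Z\calG\,(\pz Z-\xi)$. So \eqref{extended} is equivalent to \eqref{normal} when $\xi=\pz Z$ initially.

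With $\psi=e^{-2\beta\tau}$, define on $S$
\[
X=\psi L\xi_1\nabla z,\qquad \Pi=\psi L^2\xi_2,\qquad Y=\psi L\xi_3\nabla z,\qquad \calZ=(Z,X,\Pi,Y).
\]

\begin{prop}\label{prop:lift}
System \eqref{extended} is the restriction to invariant fields of an invariant system on $S$,
\begin{equation}\label{lift}
\pt\calZ=\calA(\tau,x,Z)\cdot\nabla\calZ+\calF(\tau,x,\calZ),
\end{equation}
with smooth coefficients. The symbol of $\calA$ is symmetric with respect to a positive definite matrix $\calA^0(\tau,x,Z)\approx1$. For $|Z|\le\eta_0$ and $|\calZ|\le1$, the quantities
\[
\calA^0,\qquad \pt\calA^0,\qquad \calA/(\eps L),\qquad \calF,\qquad \calF|_{\calZ=0}/\eps
\]
remain bounded under repeated application of $L\nabla_x$ and $\p_\calZ$.
\end{prop}
\begin{proof}
We multiply the equations for $\xi_1$ and $\xi_3$ by $\psi L\nabla z$, and the equation for $\xi_2$ by $\psi L^2$. We use the identities
\[
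\psi L\xi_2\nabla z=\Pi\,\mathsf n,\qquad 4\psi q\xi_1=\mathsf n\cdot X,\qquad 4\psi q\xi_3=\mathsf n\cdot Y,\qquad \psi q\xi_2=qL^{-2}\Pi,
\]
\[
4\psi^2L^2q\xi_1^2=|X|^2,\qquad 4\psi^2L^2q\xi_1\xi_3=X\cdot Y .
\]
They express every term without derivatives of $\xi$ as a polynomial in $(X,\Pi,Y,\mathsf n)$, with two exceptions. The exceptions are $\p_{Z_1}F_2\,\xi_1$ and $\p_{Z_3}F_2\,\xi_3$ in the equation for $\xi_2$, which lack an explicit factor $q$. By statement 2 of Proposition \ref{prop:normal} and \eqref{div},
\[
\p_{Z_1}F_2\,\xi_1+\p_{Z_3}F_2\,\xi_3-P_2\pz(q\xi_1)=-\tfrac14P_2\operatorname{div}(\xi_1\nabla z)+qL^{-2}\big(\calO(1)\xi_1+\calO(1)\xi_3\big).
\]
The last term is now covered by the identities. We also have
\[
\nabla_{\nabla z}(\xi_1\nabla z)=\big(4q\pz\xi_1+2(1-2z)\xi_1\big)\nabla z .
\]
Thus the only derivative terms in the system are
\begin{align*}
\pt X&=-P_1L\nabla\Pi+\tfrac14R_1L\nabla_{\mathsf n}X+\cdots,\\
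\pt\Pi&=-\tfrac14P_2L\operatorname{div}X+\tfrac14R_2L\nabla_{\mathsf n}\Pi+\cdots .
\end{align*}
They are symmetrized by the matrix $\calA^0$ that equals $P_2/(4P_1)$ on the $X$ components and $1$ on the others.

The remaining coefficients lie in $\calO(1)$. Indeed, a factor $\psi^{-1}$ occurs only together with some $P_i$ or $R_i$, or a derivative of these, and $\eps\psi^{-1}\le1$. Finally, $\calF|_{\calZ=0}$ consists of the functions $F_i|_{Z=0}$ and their $L^2\pz$-derivatives, multiplied by $1$, $\psi$ or $\psi\mathsf n$.
\end{proof}

We use the classical theory of quasilinear symmetric hyperbolic systems on a closed manifold; see \cite{Kato} and \cite[Chapter 16]{Taylor}. Smooth data launch a unique smooth solution. It continues as long as its $C^1$ norm is bounded and its values stay in a compact subset of the region where the coefficients are defined.

By uniqueness, invariant data for \eqref{lift} give invariant solutions. Hence admissible data launch a unique smooth local solution of \eqref{main}, provided $|Z|<\eta_0$ initially. We now check this.

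At $\tau=0$ we have $L^2\approx z+z_*$, $c^2\approx\delta$ and $V\approx1$. So $\lambda_0\gtrsim\delta^{\alpha/4}$ and $W/z\gtrsim\delta^{\alpha/4+5/8}$. By \eqref{constraint} and the averaging formula in \eqref{m0}, the $(z+z_*)\pz$-derivatives of $(\sm-\sm_0)/z$ are $O(\delta^{\alpha+1})$. Definition \ref{def:data} therefore gives
\begin{equation}\label{initial}
\|\calZ(0)\|_N\lesssim\delta .
\end{equation}

\section{Energy Estimates I: Pointwise Bounds}\label{sec:low}
\begin{defn}[Bootstrap Assumption]\label{def:boot}
The solution exists on $[0,\tau_*]$ and satisfies
\[
E:=\sup_{0\le\tau\le\tau_*}\|\calZ(\tau)\|_N\le\delta^{4\beta}.
\]
\end{defn}
For small $\delta$ this implies $|\calZ|\le\eta_0/2$. It also implies $q|\pz Z_1|+L^2|\pz Z_2|\lesssim e^{2\beta\tau}$.

\begin{prop}\label{prop:low}
Under the bootstrap assumption,
\[
|Z|\lesssim\delta^{8\beta},\qquad |Z_2|+|\mfE|\lesssim\delta^{8\beta}e^{-6\beta\tau}.
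\]
\end{prop}
\begin{proof}
By statement 3 of Proposition \ref{prop:normal}, $|f|\le2$. In view of \eqref{Wgrows}, $Z_2$ solves a linear ODE with damping at least $\frac12$ and source $O(\delta^{8\beta}e^{-6\beta\tau})$. With \eqref{initial}, this gives the bound for $Z_2$, and then the bound for $\mfE$.

Fix $0<z<1$ and set
\[
D_1=\log\frac{1-\Omega}\Omega-\log\frac\Lambda{1-\Lambda},\qquad D_2=\log\frac b{\bar b}=\Lambda Z_1 .
\]
By \eqref{Omega} and Step 1 in the proof of Proposition \ref{prop:normal}, $|D_1|\lesssim|Z|$. Equation \eqref{dOmega} gives
\[
\pt D_1=-\tfrac32(w-\bar w)+\frac{(1+w)\Lambda}{1-\Omega}\,\mfE,\qquad \pt D_2=\tfrac32(\bar\Omega-\Omega)+\Lambda\mfE .
\]
Therefore
\begin{equation}\label{D12}
|\pt D_1|\lesssim\frac{\bar y}{(1+\bar y)^{1+\sigma}}|D_2|+|\mfE|,\qquad |\pt D_2|\lesssim\Lambda(1-\Lambda)|D_1|+\Lambda|\mfE| .
\end{equation}
The first coefficient has a bounded time integral, because $\pt\log\bar y\gtrsim1$. By \eqref{logistic}, the second satisfies $\int_0^\tau\Lambda(1-\Lambda)\lesssim\Lambda(\tau)$. Gr\"onwall's inequality gives $|D_1|+|D_2|\lesssim\delta^{8\beta}$.

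We integrate the second inequality in \eqref{D12} once more. Since $\Lambda$ is nondecreasing, we get $|D_2|\lesssim\delta^{8\beta}\Lambda$. This is the bound for $Z_1$. Finally, \eqref{Omega} gives
\[
\Lambda Z_3=\log\frac{\calR(y)}{\calR(\bar y)}-D_2+\log\big(1-\Lambda+\Lambda e^{D_1}\big)=O\big(|D_2|+\Lambda|D_1|\big).
\]
This is the bound for $Z_3$. The endpoints follow by continuity.
\end{proof}

\section{Energy Estimates II: Main Energy Inequality}\label{sec:high}
\begin{prop}\label{prop:high}
There is $N$, depending only on the equation of state, $\mu_*$ and $A_*$, such that the bootstrap assumption implies $E\lesssim\delta^{8\beta}$ for small $\delta$.
\end{prop}
\begin{proof}
Let $\chi\ge0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Fix $x\in S$, write $\ell=\ell(\tau,x)$ and $\calZ_N=\nabla^N\calZ$, and define
\[
\calE(\tau,x)=\ell^{2N-d}\int_S\chi\Big(\frac{\operatorname{dist}(x,\cdot)}\ell\Big)\,\big\langle\calA^0\calZ_N,\calZ_N\big\rangle .
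\]
The ball $B(x,2\ell)$ is covered by a bounded number of the balls that define the norms. Hence
\[
\|\calZ\|_N^2\approx\sup_x\calE+\|\calZ\|_{N-1}^2 .
\]

Apply $\nabla^N$ to \eqref{lift} and expand $\calF$ at $\calZ=0$. This gives
\[
\pt\calZ_N=\calA\cdot\nabla\calZ_N+\p_\calZ\calF(\tau,\cdot,0)\,\calZ_N+\mathfrak R .
\]
By Proposition \ref{prop:lift}, the coefficient $\calA/\ell$ and its derivatives at scale $\ell$ are $O(\eps e^{\beta\tau})=O(\delta^{8\beta})$. So the commutator with $\calA$ contributes $O(\delta^{8\beta}\|\calZ\|_N)$ to the scaled norm of $\mathfrak R$. The constant term of $\calF$ contributes $O(\delta^{8\beta})$. The commutator with its linear term contributes $O(\|\calZ\|_{N-1})$. By the algebra property, the quadratic remainder contributes $O(\|\calZ\|_N^2)$. Altogether,
\[
\ell^{N-d/2}\|\mathfrak R\|_{L^2(B(x,2\ell))}\lesssim\delta^{8\beta}+\|\calZ\|_{N-1}+\|\calZ\|_N^2 .
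\]

We now differentiate $\calE$ in time. There are four kinds of terms.
\begin{itemize}
\item Since $\pt\log\ell\le-\beta$, the prefactor contributes at most $-(2N-d)\beta\calE$, and the cutoff contributes a nonpositive term.
\item The matrix $\p_\calZ\calF(\tau,\cdot,0)$ and the total time derivative of $\calA^0$ are bounded pointwise, independently of $N$. They contribute at most $C_0\calE$.
\item The term $\calA\cdot\nabla\calZ_N$ is integrated by parts, using the symmetry. It contributes $O(\delta^{8\beta}\|\calZ\|_N^2)$.
\item The remainder $\mathfrak R$ is estimated by the Cauchy--Schwarz inequality.
\end{itemize}
We fix $N>\frac d2+3$ with $(2N-d)\beta\ge C_0+1$. Then
\begin{equation}\label{energy}
\pt\calE+\calE\lesssim\|\calZ\|_N\big(\delta^{8\beta}+\|\calZ\|_{N-1}+\|\calZ\|_N^2\big).
\end{equation}
Integrate \eqref{energy}, take the supremum in $x$ and $\tau$, and use \eqref{initial}. We obtain
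\[
E\lesssim\delta^{8\beta}+\sup_\tau\|\calZ\|_{N-1}+E^2 .
\]
By \eqref{interp} and the smallness of $E$, this gives $E\lesssim\delta^{8\beta}+\sup|\calZ|$.

It remains to pass from $\calZ$ to $Z$. We have $|X|+|Y|\lesssim\ell|\nabla Z|$ and $|\Pi|\lesssim\ell^2|\pz Z_2|$, and $|\pz Z_2|=|\nabla Z_2|/(2\sqrt q)$. Where $\sqrt q\gtrsim\ell$, this gives $|\Pi|\lesssim\ell|\nabla Z_2|$. Where $\sqrt q\ll\ell$, we use that $\nabla Z_2$ vanishes on $\{q=0\}$, which lies at distance $\approx\sqrt q$. This gives $|\Pi|\lesssim\sup\ell^2|\nabla^2Z_2|$.

Applying \eqref{interp} to $Z$, we conclude that $\sup|\calZ|\le\eta E+C_\eta\sup|Z|$ for every $\eta>0$. We choose $\eta$ small and invoke Proposition \ref{prop:low}.
\end{proof}

\section{The Global Collapse Theorem}\label{sec:main}
Below, $F\sim G$ means that $F/G$ has a finite positive limit, and $\mathrm{Kr}=R_{\mu\nu\kappa\lambda}R^{\mu\nu\kappa\lambda}$ is the Kretschmann scalar.

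\begin{thm}[Main Theorem: The Precise Version]\label{thm:main}
Assume (A1)--(A3), and fix $\mu_*\in(0,\frac14)$ and $A_*>1$. There exist $N_*$ and $\delta_*>0$ such that the following statements hold for all admissible data with $\delta<\delta_*$.
\begin{enumerate}
\item \emph{(No breakdown before the singularity.)} System \eqref{main} has a unique smooth solution on $[0,\infty)\times[0,1]$. It satisfies
\[
|b/\bar b-1|+|\sm/\bar\sm-1|\lesssim\delta^{8\beta}\Lambda .
\]
It defines a solution of \eqref{EE} whose surface is a physical vacuum boundary for every $\tau$.

\item \emph{(Black hole formation.)} The initial ball is spacelike, and $2m/r\le2\mu_*(1+C\delta)<1$ on it. The solution joins a Schwarzschild exterior of mass $M=m|_{a=1}$, with a $C^{\alpha,1}$ metric. The initial ball extends to an asymptotically flat slice $\Sigma$, which is a Cauchy surface for its future. Future null infinity is complete, and the whole gas enters the black hole region.

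\item \emph{(Spacelike singularity.)} Put $\tau=-\log r$ in the exterior. There are $\tau_1$ and a continuous extension of the label $a$ to the exterior such that $\tau$ increases along every future-directed causal curve in $\{\tau\ge\tau_1\}$, and
\begin{equation}\label{cones}
\Big|\frac{da}{d\tau}\Big|\lesssim e^{-\tau/2},\qquad \frac{d(\text{proper time})}{d\tau}\lesssim e^{-3\tau/2},\qquad \mathrm{Kr}\gtrsim e^{6\tau}.
\end{equation}
Thus $\{\tau=\infty\}$ is a uniformly spacelike boundary in the coordinates $(-e^{-\tau/2},a)$, and no causal curve emanates from it. Every future-inextendible causal geodesic is either complete or has unbounded $\mathrm{Kr}$. In particular, the metric has no $C^2$ continuation to the future.

\item \emph{(Blow-up rates.)} Let $s$ be the proper time remaining along a fluid world line. If $0<a<1$, then $m$ has a positive limit $m_\infty(a)$, and
\[
r\sim s^{2/3},\qquad e^{-\tau}b\sim s^{-1/3},\qquad n\sim s^{-1},\qquad r^6\,\mathrm{Kr}\to48\,m_\infty(a)^2 .
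\]
At $a=0$ the collapse is isotropic, and $n\sim s^{-2/(1+k)}$. In both cases $c_s^2\to k$.
\end{enumerate}
\end{thm}

\subsection{Proof of Statement 1}
By \eqref{initial}, the bootstrap assumption holds for a short time. Proposition \ref{prop:high} improves it when $\delta$ is small. It also bounds the $C^1$ norm of $\calZ$ on finite time intervals and keeps $|Z|\le\eta_0/2$. So the solution is global, and Proposition \ref{prop:low} holds for all $\tau$. Lemma \ref{lem:EE} shows that it solves \eqref{EE}. Finally $c_s^2\approx(1-z)c^2$, which is the physical vacuum condition.

We record some consequences. We have $|U|\approx\sqrt zV$, so $H\approx e^\tau V\gtrsim e^{3\tau/2}$. Since $W\lesssim\sqrt zV$ and $\Lambda^2/z\le\lambda$,
\begin{equation}\label{tilt}
\frac{|\Gamma-1|}{|U|}\lesssim|Z_2|,\qquad \frac{|\Upsilon|}{|U|}\lesssim|Z_2|+\frac{\sqrt\lambda}V .
\end{equation}
In particular $\Gamma-U\ge1$.

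\subsection{Proof of Statements 2 and 3}
\noindent\textbf{Step 1} (The initial slice). By \eqref{metric},
\begin{equation}\label{dtau}
d\tau=H\Big(\theta^0-\frac\Upsilon{|U|}\theta^1\Big).
\end{equation}
At $\tau=0$ we have $|\Upsilon|/|U|\lesssim\delta^{\alpha+1}$, so the initial ball is spacelike. There $2m/r=z\sm\le\mu(1+C\delta)$ by \eqref{constraint}.

\medskip\noindent\textbf{Step 2} (The exterior). By \eqref{mainm}, $m$ equals a constant $M$ on the surface. Write the Schwarzschild metric as
\[
-(1-2M/r)\,dv^2+2\,dv\,dr+r^2g_{S^2}.
\]
In it, consider the curve $r=e^{-\tau}$, $v=v(\tau)$, where
\[
\frac{dv}{d\tau}=\frac1{H(\Gamma-U)}\Big|_{a=1}\lesssim e^{-3\tau/2}.
\]
This curve is timelike and has the same proper time as the surface. We attach the part of Schwarzschild that lies outside it, including all later values of $v$.

To check regularity, extend $v$ into the gas by $(e_0-e_1)v=0$. Since $(e_0-e_1)r=U-\Gamma<0$, the pair $(v,r)$ is a smooth coordinate system near the surface. In it,
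\[
g=-e^{2\varphi}(1-2m/r)\,dv^2+2e^\varphi dv\,dr+r^2g_{S^2}.
\]
We have $g(e_0,\p_r)=(\Gamma-U)^{-1}=e^\varphi e_0v$, so $\varphi=0$ on the surface. The Einstein equations give $\p_r\varphi=4\pi rT_{rr}$ and $\p_rm=-4\pi r^2T^v{}_v$. Both vanish to order $\alpha$ at the surface. Hence $\varphi$ and $m-M$ extend by zero to $C^{\alpha,1}$ functions, and \eqref{EE} holds across the surface.

We continue the initial ball by any spacelike, spherically symmetric, asymptotically flat slice in $\{r>2M\}$, and call the result $\Sigma$. Its future contains the Schwarzschild future null infinity, which is complete.

\medskip\noindent\textbf{Step 3} (Light cones at late times). By \eqref{tilt}, Proposition \ref{prop:low} and Lemma \ref{lem:small}, there is $\tau_1$ such that $e^{-\tau_1}<M$ and $|\Upsilon|\le\frac12|U|$ for $\tau\ge\tau_1$. A future-directed causal vector satisfies $|\theta^1|\le\theta^0$. In the gas, \eqref{dtau} then gives $d\tau\ge\frac12H\theta^0$, and so
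\[
\theta^0\lesssim e^{-3\tau/2}d\tau,\qquad |da|=\frac{e^\tau}b|\theta^1|\lesssim\frac{d\tau}{bV}\lesssim e^{-\tau/2}d\tau .
\]

In the exterior, put $a=1+v-v(\tau)$. For $r<M$, a future-directed causal vector satisfies $dr<0$ and $0\le dv\le2|dr|/(2M/r-1)$. Its length is at most $|dr|(2M/r-1)^{-1/2}$. This proves the first two bounds in \eqref{cones}. It also shows that $\{\tau\ge\tau_1\}$ is a future set, and therefore lies in the black hole region.

\medskip\noindent\textbf{Step 4} (Curvature). In the gas, splitting the curvature into its Weyl and Ricci parts gives
\begin{equation}\label{Kr}
\mathrm{Kr}=48\frac{m^2}{r^6}(1-\Omega)^2+64\pi^2\Big(\frac53\rho^2+2\rho p+3p^2\Big).
\end{equation}
Since $4\pi\rho=3\Omega m/r^3$, we get $\mathrm{Kr}\gtrsim m^2/r^6\gtrsim e^{6\tau}$. In the exterior, $\mathrm{Kr}=48M^2e^{6\tau}$.

\medskip\noindent\textbf{Step 5} (Global structure). Follow the two radial null rays from any point into the past. By Step 3, their portions in the gas lie in a compact set of the form $\{0\le\tau\le\tau_2\}$. On this set, $a$ changes monotonically along them at a rate bounded below. Their portions in the exterior are Schwarzschild rays. So each ray reaches $\Sigma$, possibly after passing through the center. The causal past of every point is therefore compact, and $\Sigma$ is a Cauchy surface.

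Now consider a future-inextendible causal geodesic. If it meets $\{\tau\ge\tau_1\}$, then $\tau\to\infty$ along it, and $\mathrm{Kr}\to\infty$. Otherwise it eventually leaves the compact part $\{\tau\le\tau_1\}$ of the gas, by global hyperbolicity. It then stays in the Schwarzschild region $r\ge2M$, where it is complete.

A $C^2$ future extension would contain a timelike geodesic that leaves our spacetime in finite proper time with bounded $\mathrm{Kr}$. This is impossible.

\subsection{Proof of Statement 4}
Fix $0<a<1$. By \eqref{logistic}, $1-\Lambda$ decays exponentially, and so does $\Omega\approx1-\Lambda$. By Proposition \ref{prop:low} and \eqref{mainm}, both $f-\frac32$ and $\pt\log\sm$ are integrable in $\tau$. Hence $b\sim e^{3\tau/2}$ and $m\to m_\infty(a)>0$.

Since $Z_2\to0$, we have $U^2/(ze^\tau\sm)\to1$. So $H\sim e^{3\tau/2}$ and
\[
s=\int_\tau^\infty\frac{d\tau'}H\sim e^{-3\tau/2}.
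\]
The rates now follow from \eqref{density} and \eqref{Kr}.

At $a=0$ we have $b=1$, $\Omega=1$ and $n\sim e^{3\tau}$. By (A3), $\sm=\mu\calR(y)\sim e^{3k\tau}$. Thus $H\sim e^{3(1+k)\tau/2}$, which gives $n\sim s^{-2/(1+k)}$. In both cases $y\to\infty$, so $c_s^2\to k$. This completes the proof of Theorem \ref{thm:main}.\qed

\end{document}
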